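\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Frac}{\operatorname{Frac}}
\begin{document}
\title[Surfaces of general type with $H^1(-K)\neq0$]{Surfaces of general type with $H^1(-K)\neq 0$, and the torsion of Godeaux surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

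In this paper we classify the minimal surfaces of general type whose canonical class violates Kodaira vanishing. We then bound the torsion of numerical Godeaux surfaces in every characteristic.

Over $\mathbb C$, the torsion group of a minimal surface of general type with $p_g=q=0$ and $K^2=1$ is cyclic of order at most five, by Miyaoka \cite{M} and Reid \cite{R}. Surfaces with torsion $\ZZ/2$ were found by Barlow \cite{Ba} and, as double planes, by Werner \cite{W}; they were classified by Dias and Rito \cite{DR}. This theory rests on the formula $P_2=K^2+\chi$, that is, on the vanishing of $H^1(-K)$.

In characteristic $p$, Ekedahl \cite[Theorem II.1.7]{E} proved that $H^1(-mK)=0$ for $m\ge1$, except possibly when $m=1$, $p=2$, $\chi=1$, and the surface is birationally an inseparable double cover of a K3 or rational surface. He showed that the exception does occur. We call a minimal surface of general type with $H^1(-K)\ne0$ an \emph{Ekedahl surface}. These are all the surfaces for which the plurigenus formula fails.

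\begin{thm}\label{T1}
Let $X$ be an Ekedahl surface and $d=K^2$. Then $1\le d\le 9$, $h^1(-K)=1$, $P_2=d+2$, and $X$ is algebraically simply connected. The group scheme $\Pic^\tau X$ is finite of order $2^{d+2}$. If $p_g=0$, it is $(\ZZ/2)^{d+2}$.
\end{thm}

In Section 2 we attach a surface $X(S,s,a)$ to a del Pezzo surface $S$ and two suitable sections $s,a$ of $-2K_S$.

\begin{thm}\label{T2}
Each $X(S,s,a)$ is an Ekedahl surface with $K^2=K_S^2$. Every Ekedahl surface with $K^2\ge3$, or with $K$ ample, is of this form. Any other Ekedahl surface is a specialization of surfaces $X(S,s,a)$, and its bicanonical map is a purely inseparable morphism of degree four onto a plane or a quadric cone.
\end{thm}

\begin{thm}\label{T3}
Let $p=2$ and $1\le d\le9$. In the moduli stack of minimal surfaces, the Ekedahl surfaces with $K^2=d$ form a closed set $\cE_d$ of pure dimension $d+11$. It is irreducible for $d\neq8$ and has two components for $d=8$. Its general member has $p_g=q=0$ and $K$ ample.

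At each $X(S,s,a)$ the moduli stack is smooth of dimension $d+11$, and $X(S,s,a)$ does not lift to any Artin ring in which $2\neq0$. In particular, for $d\ge3$ the components of $\cE_d$ are connected components of the moduli stack, and none of their members lifts to characteristic zero.
\end{thm}

\begin{thm}\label{T4}
Let $X$ be a minimal surface of general type with $K^2=\chi=1$, in any characteristic. Then either $\Pic^\tau X$ has order at most five and $\Tors X$ is cyclic, or $p=2$, $X$ lies in the irreducible twelve-dimensional family $\cE_1$, and $\Pic^\tau X$ has order eight. The general member of $\cE_1$ has $p_g=q=0$ and $\Tors X\cong(\ZZ/2)^3$.
\end{thm}

Ekedahl already gave examples in characteristic two with $p_g=0$ and $1\le K^2\le9$ (see the account in \cite[\S1]{LN}), and the construction in Section 2 is a form of his method of quotients by foliations. What is new, as far as we know, is the converse, together with the torsion and the moduli. Our use of two vector fields on a K3-like cover is modelled on the theory of Enriques surfaces in characteristic two \cite{BM,EHS}. The closest earlier work on Theorem \ref{T4} is that of Liedtke \cite{L}. He proved that the algebraic fundamental group has order at most six and that $\Pic X$ is reduced for $p\ge7$, and he found the non-reduced $\Pic^\tau X$ for $p=5$.

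The ground field $k$ is algebraically closed of characteristic $p$. We write $q=h^1(\cO_X)$, $\chi=\chi(\cO_X)$, $P_2=h^0(2K)$, and $\Theta$ for the tangent sheaf. Linear equivalence is denoted by $\equiv$ and numerical equivalence by $\sim$. The group scheme of numerically trivial line bundles is $\Pic^\tau X$; when it is finite, its group of points is $\Tors X$. A purely inseparable cover is a homeomorphism, so we regard sheaves on the cover as sheaves on the base.

\section{The double cover construction}

In this section $p=2$. Recall that if $Y\to Z$ is a flat double cover of a Gorenstein surface with $\cO_Y/\cO_Z=\cO_Z(M)$, then $\omega_Y$ is the pullback of $K_Z-M$.

Let $Z$ be a smooth surface, not necessarily complete, and let $s$ be a section of $-2K_Z$. In local coordinates put $\theta=(dx\wedge dy)^{-1}$ and $s=f\theta^2$. Define a derivation of $\bigoplus_{n\in\ZZ}\cO_Z(-nK_Z)$ by
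\begin{equation}\label{Ds}
D_s(g\theta^n)=(f_yg_x+f_xg_y+nf_{xy}g)\,\theta^{n+1}.
\end{equation}
This is independent of the coordinates. Indeed, if $b$ has even degree then $D_sb=ds\wedge db$. If $b$ has odd degree then
\begin{equation}\label{cartier}
D_sb=C(sb)^2+s\,C(b)^2,
\end{equation}
where $C(g\theta^{2m+1})=\sqrt{g_{xy}}\,\theta^m$ is the Cartier operator. Since $f_{xx}=f_{yy}=0$ and $f_{xy}$ is a square, one finds $D_s^2=0$ by evaluating on $x,y,\theta$. Also $D_ss=0$, and $D_{s+c^2}=D_s$ for every section $c$ of $-K_Z$.

Next we take quotients. Let $A$ be a line bundle on an integral surface $Y$. Let $D$ be a derivation of $\cR=\bigoplus_{n\in\ZZ}\cO_Y(nA)$ of degree $\pm1$ with $D^2=0$. Write $Y/D$ for the surface whose structure sheaf is the kernel of $D$ on $\cO_Y$. A point $P$ is \emph{fixed} if $Dg$ vanishes at $P$ for all $g\in\cO_{Y,P}$.

If $P$ is not fixed, choose $t\in\m_P$ such that $Dt$ is a unit of $\cR$, and put $\tau=t/Dt$. Then $D\tau=1$, and every $r\in\cR$ equals $D(\tau r)+\tau Dr$. Hence near $P$
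\[
\cR=\ker D\oplus\tau\ker D,\qquad \ker D=\cO_{Y/D}[(Dt)^{\pm1}].
\]
So $Y\to Y/D$ is a flat double cover there, and $A$ descends to $Y/D$.

\begin{lemma}\label{smooth}
Suppose that $P$ is not fixed. Then $Y/D$ is smooth at $P$ if $Y$ is smooth at $P$. The same holds if $Y$ is formally $t^2=f(x,y)$ with $f\in(x,y)^2$, and $Dx,Dy$ vanish at $P$. This vanishing is automatic if $P$ is a node, that is, if $f_{xy}(P)\ne0$.
\end{lemma}

\begin{proof}
The first statement follows from flatness, and the last from $f_xDx+f_yDy=0$. For the second, note that the quadratic part of the equation of $Y$ is nonzero on the tangent vector defined by $D$. Let $(\cO,\m)$ and $(\cO',\m')$ be the complete local rings of $Y$ and $Y/D$. Then $\cO=\cO'\oplus\cO't$, and
\[
\m/\m^2=\m'/(\m'^2+kt^2)\oplus kt .
\]
If $\cO'$ were singular, it would therefore have generators $x',y',t^2$ and one relation of order at least two in them. This relation is also an equation for $Y$, and as such its quadratic part involves only $x'$ and $y'$. These are killed by $D$, a contradiction.
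\end{proof}

The next lemma will be used in both directions.

\begin{lemma}\label{swap}
Let $Y$ be an integral projective Gorenstein surface with $\omega_Y\cong\cO_Y$. Let $D_1,D_2$ be commuting derivations of $\cR$ of square zero and of opposite degrees $\pm1$. Suppose that neither has a fixed point on an open set $Y^\circ$ with finite complement, and that the following holds on $Y^\circ$:
\begin{itemize}
\item[$(*)$] $Z=Y^\circ/D_2$ is smooth; $\ker D_2=\bigoplus\cO_Z(nK_Z)$, with $K_Z$ in the degree of $D_2$; and $D_1$ acts on $\ker D_2$ as $D_{\zeta^2}$, where $\zeta$ is any local solution of $D_2\zeta=1$.
\end{itemize}
Then $(*)$ also holds with $D_1$ and $D_2$ interchanged.
\end{lemma}

\begin{proof}
Locally $Y$ is $t^2=f(x,y)$ with $t=\zeta/\theta$, and on $\cO_Y$ we have
\[
\theta D_2=\partial_t,\qquad \theta^{-1}D_1=f_y\partial_x+f_x\partial_y+g\partial_t
\]
for some function $g$. At a singular point of $Y^\circ$, $g$ is a unit. So $Z'=Y^\circ/D_1$ is smooth by Lemma \ref{smooth}. Moreover, if $D_1\psi=0$, then $\partial_t\psi$ lies in the Jacobian ideal $J=(f_x,f_y)\cO_Y$ of $Y$.

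Let $M$ be the line bundle on $Z'$ formed by the elements of $\ker D_1$ in the degree of $D_1$. Let $D_1\tau=1$ locally, and put $\varphi=\tau^2$. We have two derivations
\[
D_2:\cO_{Z'}\to\cO_{Z'}(-M),\qquad d\varphi\wedge d:\cO_{Z'}\to\cO_{Z'}(K_{Z'}-2M),
\]
of which the second does not depend on $\tau$. Both are nonzero, since $k(Z')\ne k(Z)$ and $\varphi$ is not a square on $Z'$. Both kill $k(Y)^2$, which has index two in $k(Z')$. So the first is $\lambda$ times the second, for a rational section $\lambda$ of $M-K_{Z'}$.

The values of the second derivation generate $J$, and those of the first lie in $J$. Hence $\lambda$ is regular. Its pullback is a section of $\omega_Y^{-1}\cong\cO_Y$ outside a finite set, so it is a nonzero constant. Identify $M$ with $K_{Z'}$ by $\lambda$. Then $D_2=D_\varphi$ on functions. Both derivations have square zero, so both kill the nonzero section $D_2\psi$ of $-M$ for a suitable function $\psi$. They therefore agree in all degrees.
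\end{proof}

By a \emph{del Pezzo surface} we mean a normal projective surface $S$ with $-K_S$ nef and big, whose singular points, if any, are of type $\frac14(1,1)$. The complete local ring at such a point is the even part of $k[[x,y,t]]/(t^2-xy)$, and $\omega_S$ is the odd part. Let $S^\circ$ be the smooth locus and $d=K_S^2$. Choose
\begin{itemize}
\item a section $s\in H^0(-2K_S)$ which is not a square and is nonzero at the singular points;
\item a section $a=c^2+\lambda^2s$, where $c\in H^0(-K_S)$ and $\lambda\in k$.
\end{itemize}
Put
\[
\cB=\bigoplus_{n\in\ZZ}\cO_S(-nK_S),\qquad \cR=\cB[z]/(z^2-s),\qquad D=D_s+a\frac{\partial}{\partial z},
\]
where $z$ has degree one and $D_s$ is extended from $S^\circ$ by reflexivity. Since $D_sa=0$, we have $D^2=0$.

The surface $Y=\Spec\cR_0$ is an integral double cover of $S$, with a node over each singular point. The sheaf $A=\cR_1$ is invertible on $Y$, and $\cR=\bigoplus\cO_Y(nA)$. By duality $\omega_Y\cong\cO_Y$. We call $(S,s,a)$ \emph{admissible} if $D$ has no fixed point on $Y$, and we then set
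\[
X(S,s,a)=Y/D .
\]
Over $S^\circ$, $Y$ is given by $t^2=f$ with $t=z/\theta$, and
\begin{equation}\label{local}
Dx=f_y\theta,\qquad Dy=f_x\theta,\qquad Dt=(a\theta^{-2}+f_{xy}t)\,\theta .
\end{equation}
So over $S^\circ$ admissibility excludes one value of $a$ at each zero of $ds$. Suppose that an admissible $Y$ is singular along a curve. This curve contains no node, so it lies over $S^\circ$ and $f_{xy}$ vanishes on it. Then $a$ has no zero on it. Thus
\begin{equation}\label{degzero}
\text{every curve in the singular locus of $Y$ has $A$-degree zero.}
\end{equation}

\begin{prop}\label{construct}
$X=X(S,s,a)$ is an Ekedahl surface with $K^2=d$, and $\ker D=\bigoplus\cO_X(nK_X)$.
\end{prop}

\begin{proof}
By Lemma \ref{smooth} and \eqref{local}, $X$ is smooth. Apply Lemma \ref{swap} over $S^\circ$, with $D_1=D$ and $D_2=\partial/\partial z$. It identifies $\ker D$ outside a finite set, and hence everywhere. Since $K_X$ pulls back to $A$, it is nef and $K_X^2=A^2/2=d$. The sequence
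\[
0\to\cO_X\to\cO_Y\xrightarrow{D}\cO_X(K_X)\to0
\]
does not split, because $H^0(Y,-A)=0$. So $H^1(-K_X)\ne0$.
\end{proof}

A smooth del Pezzo surface is $\PP^1\times\PP^1$, its specialization $\mathbb F_2$, or a blowup of $\PP^2$ at $9-d$ possibly infinitely near points. It has $h^0(-K_S)=d+1$ and $h^0(-2K_S)=3d+1$ \cite{De}. So the triples $(S,s,a)$ with $S$ smooth form one irreducible family for each $d\ne8$ with $1\le d\le 9$, and two for $d=8$.

\begin{prop}\label{general}
The general triple in each of these families is admissible, and $X(S,s,a)$ has $p_g=q=0$ and ample canonical class.
\end{prop}

\begin{proof}
We may take $-K_S$ ample, which will make $K_X$ ample. If $d\ge2$, then $-2K_S$ is very ample, so $s\mapsto ds(P)$ has rank two at every point $P$. If $d=1$, then $|-2K_S|$ defines a double cover of a quadric cone, which is separable because $S$ has Picard number nine. So the rank is two in general, and at least one except over the vertex. In both cases a dimension count shows that $ds$ has finitely many zeros for general $s$. For general $s$ the sections $c^2+\lambda^2s$ have no common zero. By \eqref{local}, the general $a$ is admissible.

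We have $2\chi(\cO_X)=\chi(\cO_Y)=2$, so it remains to prove $p_g=0$. This means that $D$ is injective on $H^0(Y,A)=H^0(-K_S)\oplus kz$. If $D_sc=0$, then $C(sc)=0$ by \eqref{cartier}, as $s$ is not a square. Let $\Gamma$ be the curve $s=0$. The map $c\mapsto C(sc)$ on $H^0(-K_S)=H^0(\omega_\Gamma)$ is dual to Frobenius on $H^1(\cO_\Gamma)$. It is bijective when $\Gamma$ is the union of two ordinary elliptic curves of $|-K_S|$ meeting transversally. Such pairs exist on $\PP^1\times\PP^1$ and on $\PP^2$, and hence on the blowup of $\PP^2$ at $9-d$ of their intersection points. So $D_s$ is injective on $H^0(-K_S)$ for general $(S,s)$. Finally $a=Dz$ moves in a space of dimension $d+2$, so in general it is not in $D_sH^0(-K_S)$.
\end{proof}

\section{The double cover of an Ekedahl surface}

The following is Ekedahl's argument, with a torsion twist allowed. We shorten it by using the theorem of Gu, Sun and Zhou \cite{GSZ} that $\chi>0$ for every surface of general type in positive characteristic.

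\begin{prop}\label{ek}
Let $X$ be minimal of general type, let $L\sim mK$ with $m\ge1$, and suppose $H^1(-L)\ne0$. Then $p=2$, $m=1$, $\chi=1$, $2L\equiv2K$, and $X$ is an Ekedahl surface.
\end{prop}

\begin{proof}
By Mumford's vanishing theorem $p>0$. The bundle $L$ comes from an ample bundle on the canonical model, which has rational singularities. So $H^1(-nL)=0$ for large $n$. Hence for some $M=p^jL$ there is a nonzero class $(e_{ij})\in H^1(-M)$, on an affine cover, which is killed by Frobenius. Write $e_{ij}^p=\varphi_i-\varphi_j$. The equations
\[
\tau_i^p=\varphi_i,\qquad \tau_i-\tau_j=e_{ij}
\]
define a flat cover $Y\to X$ of degree $p$. It is integral: otherwise the $\varphi_i$ would be $p$-th powers on the normal surface $X$, and the class would vanish.

By adjunction $\omega_Y$ is the pullback of $K-(p-1)M$. The sheaf $\cO_Y$ has a filtration with quotients $\cO_X(iM)$ for $0\le i<p$. Riemann--Roch gives $\chi(\cO_Y)\ge p\chi\ge2$, so $\omega_Y$ has a section. This forces $p=2$, $m=1$, $M=L$ and $\omega_Y\cong\cO_Y$. Then $2\chi=2-h^1(\cO_Y)$, so $\chi=1$ and $H^1(\cO_Y)=0$. Taking norms gives $2L\equiv2K$.

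Let $A$ be the pullback of $L$, and $d=K^2$. Then $h^0(A)\ge\chi(A)=\chi(L)+\chi(2L)=d+2$. The square of a section of $A$ is a section of $2L$ on $X$. So $P_2\ge d+2>\chi(2K)$, and $H^1(2K)\neq0$.
\end{proof}

For the rest of this section and the next two, $X$ is an Ekedahl surface, $d=K^2$, and $Y$ is the cover just constructed, with $L=K$. Put $\cR=\bigoplus\cO_Y(nA)$, $R_n=H^0(nA)$ and $R=\bigoplus R_n$. The derivations $\partial/\partial\tau_i$ glue to a derivation $D$ of $\cR$ of degree one. It has square zero and no fixed points, and there are exact sequences
\begin{equation}\label{seq}
0\to\cO_X(nK)\to\cO_Y(nA)\xrightarrow{D}\cO_X((n+1)K)\to0 .
\end{equation}

\begin{prop}\label{van}
$H^1(Y,nA)=0$ for every integer $n$.
\end{prop}

\begin{proof}
We know this for $n=0$, so by duality it is enough to treat $H^1(-nA)$ for $n\ge1$. Let $\bar Y$ be the normalization of $Y$. Then $\cO_{\bar Y}/\cO_X=\cO_X(K+Z)$ with $Z\ge0$, and $\cO_{\bar Y}/\cO_Y=\cO_Z(K+Z)$.

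We first show that $H^1(Y,-nA)\to H^1(\bar Y,-nA)$ is injective. If not, $\cO_Z(K+Z-nK)$ has a nonzero section. Take $0<Z'\le Z$ minimal such that this section lies in the subsheaf $\cO_{Z'}(K+Z'-nK)$. It is then nonzero on every reduced component of $Z'$, so $(K+Z')Z'\ge nKZ'\ge0$. Let $Y'$ be the double cover between $\bar Y$ and $Y$ with $\cO_{Y'}/\cO_X=\cO_X(K+Z')$. Then
\[
\chi(\cO_{Y'})=2+\tfrac12(K+Z')Z'\ge2 .
\]
But $Y'$ is integral and $\omega_{Y'}$ is the pullback of $-Z'$, so $\chi(\cO_{Y'})\le1$. This proves the injectivity.

Now suppose that Frobenius kills a nonzero class in $H^1(Y,-nA)$. As in Proposition \ref{ek} we get a double cover $Y''\to Y$, which is integral because the class is nonzero on $\bar Y$. Its dualizing sheaf is the pullback of $-nA$, while $\chi(\cO_{Y''})=\chi(\cO_Y)+\chi(nA)=4+n^2d$. This is impossible. So $H^1(-nA)$ injects into $H^1(-4nA)$, which vanishes by \eqref{seq} and Proposition \ref{ek}.
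\end{proof}

It follows that $\dim R_n=n^2d+2$ for $n\ge1$. From \eqref{seq} with $n=-1$ we get $h^1(-K)=1$, so that $P_2=d+2$ and $Y$ is determined by $X$. Comparing dimensions gives
\begin{equation}\label{squares}
DR_1\subset H^0(X,2K)=\{b^2: b\in R_1\}.
\end{equation}

We also note that $D$ has no fixed point on $\Proj R$. Indeed, for large even $n$ the space $DR_n=H^0((n+1)K)$ has no base point, by \eqref{seq}. Given a point, choose $r\in R_n$ and a square $r'\in R_n$ such that $Dr$ and $r'$ are nonzero there. Then $D(r/r')=Dr/r'$ is nonzero there.

\section{The torsion group of $X$}

\begin{prop}\label{pic}
$\Pic^\tau X$ is the subgroup scheme of the vector space $R_1$ defined by $Db=b^2$.
\end{prop}

\begin{proof}
A numerically trivial line bundle on $Y$ has Euler characteristic two. So it or its inverse has a section, and it is trivial. Since also $H^1(\cO_Y)=0$, the scheme $\Pic^\tau Y$ is trivial.

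Let $\Lambda$ be an Artinian local $k$-algebra and let $N\in(\Pic^\tau X)(\Lambda)$. The pullback of $N$ to $Y_\Lambda$ has a generator $e$, unique up to $\Lambda^*$. The operator $D$ acts on $N\otimes\cR$, and $De=be$ for a unique $b\in R_1\otimes\Lambda$. The equation $D^2=0$ gives $Db=b^2$. We recover $N$ as the kernel of $D+b$ on $\cO_{Y_\Lambda}$, and tensor products correspond to sums.

Conversely, let $Db=b^2$. Near any point choose $\tau$ vanishing there with $D\tau=1$. Then $1+b\tau$ is a unit killed by $D+b$. So the kernel of $D+b$ is a line bundle on $X_\Lambda$ with trivial pullback, and it gives back $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $b_1,\dots,b_{d+2}$ be a basis of $R_1$. By \eqref{squares} we can write $Db_i=\sum_j m_{ij}b_j^2$. For $b=\sum\lambda_ib_i$ the equation $Db=b^2$ reads
\[
\lambda_j^2=\sum_i m_{ij}\lambda_i\qquad(1\le j\le d+2).
\]
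This defines a finite scheme of length $2^{d+2}$. If $p_g=0$, then $q=0$ and the scheme is reduced, so it is $(\ZZ/2)^{d+2}$.

Since $\Pic^\tau X$ is finite, the first Betti number vanishes. Noether's formula then gives $b_2(X)=10-d$, so $d\le9$. A connected \'etale cover of $X$ of degree $n$ pulls back to an integral cover of $Y$ with trivial dualizing sheaf and Euler characteristic $2n$. Hence $n=1$.
\end{proof}

\section{The del Pezzo surface $S$}

To recover $S$ from $X$ we need a second derivation of $\cR$. The sections $\varphi_i=\tau_i^2$ of $-2K$ differ by squares. So the $D_{\varphi_i}$ glue to a derivation $\delta$ of $\bigoplus\cO_X(nK)$ of degree $-1$, which is nonzero on $k(X)$. By \eqref{cartier}, for a local section $e$ of $-K$,
\begin{equation}\label{root}
\delta e=\bigl(C(\varphi_ie)+\tau_iC(e)\bigr)^2
\end{equation}
is the square of a section of $-A$. The square roots of the $\delta e_{ij}$ form a cocycle. Since $H^1(-A)=0$, there are local sections $w_i$ of $-A$ with $\delta e_{ij}=w_i^2-w_j^2$. We can therefore extend $\delta$ to a derivation $\partial$ of $\cR$ by setting
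\[
\partial\tau_i=w_i^2 .
\]
Evaluating on $\tau_i$ shows that $\partial^2=0$ and $\partial D=D\partial$. The extension is unique, since two extensions of degree $-1$ differ by $D$ times a section of $-2A$. There are now two cases, according to the map $\partial:R_1\to R_0=k$.

\begin{prop}\label{main}
If $\partial R_1\ne0$, then $X=X(S,s,a)$, where $S=Y/\partial$.
\end{prop}

\begin{proof}
Choose $z\in R_1$ with $\partial z=1$, and put $\cB=\ker\partial$ and $s=z^2$. Then $\cR=\cB\oplus\cB z$.

Let $P$ be a fixed point of $\partial$. Take coordinates $x,y$ on $X$ at $P$, and put $\eta=dx\wedge dy$. Add a section of $-K$ to $\tau_i$ to obtain $\tau$ such that $t=\tau\eta$ vanishes at $P$. Write $t^2=f$, $h=f_{xy}$ and $v=\eta\partial$. By \eqref{Ds},
\[
\partial\eta=h,\qquad vx=f_y,\qquad vy=f_x,\qquad vt=\eta^2\partial\tau+ht .
\]
Write $z=\zeta\eta$. Then $1=v\zeta+h\zeta$, so $h$ and $\zeta$ are units at $P$. Thus $P$ is a node of $Y$, and there are only finitely many fixed points.

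By \eqref{root}, $\eta^2\partial\tau$ is a square in $\cO_Y$. It vanishes at $P$, so it lies in $\m_P^2$. Hence $v/h$ acts as the identity on $\m_P/\m_P^2$. Also $v/h$ is idempotent, because $v^2=hv$ and $vh=0$. So it defines a $\ZZ/2$-grading of $\hat\cO_{Y,P}$ with three odd generators and one even relation. Splitting off the term $xy$ by a graded change of variables puts the relation in the form $xy=t^2u$, with $u$ an even unit, which we absorb into $x$. So $S$ has a singularity of type $\frac14(1,1)$ at $P$. Near $P$ the sheaf $\cB_n$ is $\eta^n$ times the part of $\cO_Y$ of the parity of $n$. It is reflexive, and $s$ generates $\cB_2$.

Apply Lemma \ref{swap} away from the fixed points, with $D_1=\partial$ and $D_2=D$. It shows that $S$ is smooth there, that $\cB=\bigoplus\cO_S(-nK_S)$, and that $D$ acts on $\cB$ as $D_s$. As $-2K_S$ pulls back to $2A$, the surface $S$ is del Pezzo. Finally $a=Dz$ has the form $(c+\lambda z)^2=c^2+\lambda^2s$ by \eqref{squares}.
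\end{proof}

Let $T\subset R$ be the subring generated by $R_1$, and let $\Sigma=\Proj T\subset\PP^{d+1}$. By \eqref{squares}, $D$ preserves $T$, and the bicanonical image of $X$ is the Frobenius twist of $\Sigma$.

\begin{prop}\label{special}
If $\partial R_1=0$, then $d\le2$, $\Sigma$ is a plane or a quadric cone, and the bicanonical map is a purely inseparable morphism of degree four. Moreover $K$ is not ample, and $R=T[w]/(w^2-\sigma)$, where $\deg w=4-d$ and $\sigma\in T$.
\end{prop}

We prove this in three steps.

\begin{claim}
$\Sigma$ is a surface of degree $d$, and $R_1$ defines a purely inseparable morphism $Y\to\Sigma$ of degree two.
\end{claim}

Suppose that $\Sigma$ is a curve. The Albanese variety of $X$ is trivial, so the moving part of $|2K|$ is $(d+1)F$ for a linear pencil $|F|$. From $(d+1)KF\le2d$ we get $KF=1$, so $F^2$ is odd. The index theorem gives $d=F^2=1$ and $F\sim K$, so that $2K\equiv2F$. Let $x_0,x_1$ span the pencil. They are coordinates at its base point $P$, and $H^0(2K)$ is spanned by $x_0^2,x_0x_1,x_1^2$. By \eqref{squares}, $x_0x_1=r^2$ with $r\in R_1$. If $\eta$ generates $K$ at $P$, then $\cO_X[r/\eta]$ has a node at $P$. So it is normal and equals $\cO_Y$. But $Dr\in H^0(2K)$ vanishes at $P$, so $P$ is fixed by $D$. This is a contradiction.

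So $\Sigma$ is a nondegenerate surface, and $\deg\Sigma\ge d$. Since $\partial$ kills $k(\Sigma)$, the extension $k(Y)/k(\Sigma)$ is inseparable. The bicanonical map has degree $2[k(Y):k(\Sigma)]\ge4$, and $(2K)^2=4d$. Thus equality holds throughout, and by the index theorem $|2K|$ has no base points. This proves the claim.

By del Pezzo's theorem \cite{EH}, $\Sigma$ is a plane, a Veronese surface, a smooth rational normal scroll, or a cone over a rational normal curve. In particular $T$ is normal. Note that $D$ does not kill $k(\Sigma)$. If it did, we would have $k(\Sigma)=k(X)$, and $\partial$ does not kill $k(X)$.

\begin{claim}
$\Sigma$ is neither a smooth scroll nor a Veronese surface.
\end{claim}

In either case there would be $b,c\in R_1$ and $u\in k(\Sigma)$ with $ub,uc\in R_1$ and $\Frac T=k(u,b,c)$. Applying $D$ to $(ub)c=b(uc)$ gives
\[
c\,D(ub)+ub\,Dc+b\,D(uc)+uc\,Db=0 .
\]
By \eqref{squares}, the four derivatives are squares in $\Frac T$. But $c,ub,b,uc$ are independent over the squares. So $D$ kills $\Frac T$, which we have just excluded.

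\begin{claim}
If $\Sigma$ is a cone, then $d\le2$.
\end{claim}

Suppose $d\ge3$. Then $\Frac T=k(u,b,c)$, and $R_1$ has the basis $c,b_0,\dots,b_d$ with $b_i=u^ib$. Let $\nu$ be the order of vanishing in $b$, extended to a valuation of $\Frac R$. Let $\mathfrak p\subset R$ be the ideal on which $\nu>0$; it defines the point of $\Proj R$ over the vertex. The square of an element of $R$ lies in $T$, so each element of $R_n$ is a constant multiple of $c^n$ modulo $\mathfrak p$. We show that $D\mathfrak p\subset\mathfrak p$. This contradicts the absence of fixed points on $\Proj R$.

By \eqref{squares}, each $Db_i$ is a linear combination of $c^2$ and the $b_j^2$. Since $Db_{i+2}=u^2Db_i$ and $d\ge3$, the term $c^2$ never occurs. So $\nu(Db_i)\ge2$, and $D$ preserves the ideal $(b_0,\dots,b_d)^2$ of $T$, which is the ideal on which $\nu\ge2$.

The trace map of $Y\to\Sigma$ gives a nonzero $T$-linear map from $R$ to $\omega_T=\bigoplus H^0(\omega_\Sigma(n))$. It kills $1$, and its kernel has rank one, so the kernel is $T$. It is surjective, because for $n\ge1$
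\[
\dim T_n=1+\tfrac12\bigl(n^2d+n(d+2)\bigr),\qquad \dim(\omega_T)_n=1+\tfrac12\bigl(n^2d-n(d+2)\bigr),
\]
and these add up to $\dim R_n$. The module $\omega_T$ is generated by elements $\gamma,u\gamma,\dots,u^{d-2}\gamma$ of degree two. Lift them to $r_0,\dots,r_{d-2}\in\mathfrak p\cap R_2$. The $b_i$ and the $r_j$ generate $\mathfrak p$.

For $0\le j<d-2$, the element $b_0r_{j+1}+b_1r_j$ has trace zero, so it lies in $T$. It has $\nu>1$, hence $\nu\ge2$, and the same is then true of its derivative. It follows that $\nu(Dr_{j+1}+uDr_j)\ge1$. Write $Dr_j=\mu_jc^3$ modulo $\mathfrak p$, with $\mu_j\in k$. Then $\mu_{j+1}+u\mu_j=0$, so $\mu_j=\mu_{j+1}=0$. As $d\ge3$, all the $\mu_j$ vanish, and the claim follows.

\smallskip
To finish the proof of Proposition \ref{special}, choose $w\in R_{4-d}$ not in $T$. Then $w^2\in T$, and $T\oplus Tw$ has the same Hilbert function as $R$, so the two are equal. If $K$ were ample, $Y\to\Sigma$ would be finite, and so a universal homeomorphism. This is impossible, since $b_2(X)=10-d$ and $b_2(\Sigma)=1$. \qed

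\section{The moduli of $X$}

Let $p=2$, and let $\cM_d$ be the algebraic stack over $k$ of minimal surfaces of general type with $\chi=1$ and $K^2=d$ \cite{A1}. The set $\cE_d\subset\cM_d$ is closed by semicontinuity. The next claim completes the proof of Theorem \ref{T2}.

\begin{claim}\label{limit}
A surface as in Proposition \ref{special} is a specialization of surfaces $X(S,s,a)$.
\end{claim}

Write $Dw=a_0+a_1w$ with $a_0,a_1\in T$. This formula lifts $D$ to a derivation of $T[w]$ of square zero which kills $w^2-\sigma$. Since $D$ does not kill $k(\Sigma)$, there is $g\in T_{3-d}$ with $Dg\ne a_1g$. For $\ep\in k$ consider the double cover $Y_\ep$ of $\Sigma$ given by
\[
w^2-\sigma+\ep D(wg)=0 .
\]
It is separable for $\ep\ne0$, and $D$ acts on it.

For $\ep$ in a neighbourhood of $0$, $Y_\ep$ is integral and $D$ has no fixed points. The quotients $X_\ep=Y_\ep/D$ then form a flat family, and $X_0$ is the canonical model of $X$. After shrinking, $X_\ep$ has only rational double points and ample canonical class. The bundle $\cO(1)$ descends to a bundle $L_\ep$ on $X_\ep$. We have $L_\ep\sim K$ because $L_0=K$, and $H^1(-L_\ep)\ne0$ as in Proposition \ref{construct}.

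By Proposition \ref{ek}, the resolution of $X_\ep$ is an Ekedahl surface and $2L_\ep\equiv2K$. So its bicanonical system consists of the squares of $T_1$. For $\ep\ne0$ the field $k(X_\ep)$ contains the separable quadratic extension $k(Y_\ep)^2$ of $k(\Sigma)^2$. Thus the bicanonical map is not purely inseparable, and Proposition \ref{main} applies. Simultaneous resolution \cite{A2} now proves the claim.

\begin{claim}\label{smoothing}
Every $X(S,s,a)$ is a specialization of such surfaces with $S$ smooth.
\end{claim}

Let $S$ have $r$ singular points, and let $E_1,\dots,E_r$ be the exceptional $(-4)$-curves on its resolution $\tilde S$. The groups $H^1(-nK_S)$ are summands of the $H^1(nA)$, so they vanish. In particular $\tilde S$ is rational, by Castelnuovo's criterion.

The $E_i$ are independent in $\Pic\tilde S/2$. For suppose that a nonempty sum of distinct $E_i$ is $2M$. Then $M(K_{\tilde S}+M)=0$ and $h^0(-M)=0$, so $K_{\tilde S}+M$ is effective by Riemann--Roch. But it has degree $-d$ on the nef pullback of $-K_S$. The $E_i$ therefore span an isotropic subspace of dimension $r$ in a nondegenerate space of dimension $\rho(S)+r$. So $r\le\rho(S)=\rho(X)\le10-d$.

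The $d\varphi_i$ define a section $d\varphi$ of $\Omega^1_X(-2K)$. Its zeros lie under the singular points of $Y$, and nodes give simple zeros. Since
\begin{equation}\label{c2}
c_2\bigl(\Omega^1_X(-2K)\bigr)=12+d>r,
\end{equation}
$Y$ has a singular point over $S^\circ$. That is, $ds$ has a zero on $S^\circ$.

The dual of $H^2(\Theta_S)$ is $H^0(S^\circ,\Omega^1(K_S))$. For $\xi$ in this space, $\xi\wedge ds$ is a regular function on $S^\circ$ with a zero, so it vanishes. Hence $\xi=\lambda\,ds$ for a rational section $\lambda$ of $3K_S$. By \eqref{degzero}, $\lambda$ has poles only on curves orthogonal to $K_S$. Intersecting with $-K_S$ shows that $\lambda=0$. Thus $H^2(\Theta_S)=0$.

For a variety with isolated singularities and $H^2(\Theta)=0$, all formal deformations of the singularities are induced by global ones \cite[\S4]{LN}. Since $H^2(\cO_S)=0$, we obtain a projective deformation of $S$ over $k[[\ep]]$ which is given at each singular point by the even part of $k[[x,y,t,\ep]]/(t^2-xy-\ep)$. This is a smoothing, since the general fibre of the local model is the complement of a conic in $\PP^2$. On this family the sheaves $\cO(-nK)$ are locally the even or the odd part. So they are flat and restrict to the $\cO_S(-nK_S)$.

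By the vanishing of $H^1$, the sections $s$ and $c$ extend, and with them $a$, $Y$ and $D$. By properness, $D$ has no fixed points on the family. The quotient is flat with special fibre $X$, hence smooth. This proves the claim.

\begin{proof}[Proof of Theorem \ref{T3}]
By Claims \ref{limit} and \ref{smoothing}, $\cE_d$ is the closure of the image of the families in Proposition \ref{general}. The surface $X=X(S,s,a)$ determines $Y$, and it determines $D$ and $\partial$ up to scalars. By Lemma \ref{swap} and the uniqueness of $\partial$, we have $\partial=\partial/\partial z$. So $X$ determines $S$, and it determines $z$ up to the substitutions $z\mapsto\lambda z+c$. These substitutions form a group of dimension $d+2$, and they do not change $X$. Since $X$ has finitely many automorphisms, the stabilizers are finite. Counting $10-2d$ for $S$ (its moduli less its automorphisms), each family has dimension
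\[
(10-2d)+(3d+1)+(d+2)-(d+2)=d+11 .
\]
The two families with $d=8$ are distinct, because $X$ determines $S$.

Now let $X$ be any $X(S,s,a)$. We compute $h^2(\Theta_X)=h^0(\Omega^1_X(K))$. If $\xi\in H^0(\Omega^1_X(K))$, then $\xi\wedge d\varphi$ is a constant, and it is zero because $d\varphi$ has a zero by \eqref{c2}. So $\xi=\lambda\,d\varphi$, where $\lambda$ is a rational section of $3K$. By \eqref{degzero} its poles lie on $(-2)$-curves, so it is regular. Thus $h^2(\Theta_X)=h^0(3K)=3d+1$. Since $\chi(\Theta_X)=2d-10$, we get
\[
h^1(\Theta_X)-h^0(\Theta_X)=d+11 .
\]
Let $\Lambda$ be the miniversal deformation ring of $X$ over $k$. Its embedding dimension is $n=h^1(\Theta_X)$, and
\[
\dim\Lambda=h^0(\Theta_X)+\dim_X\cM_d\ge h^0(\Theta_X)+d+11=n .
\]
So $\Lambda=k[[t_1,\dots,t_n]]$. Hence $\cM_d$ is smooth of dimension $d+11$ at $X$, and $\cE_d$ contains a neighbourhood of $X$.

Over the Witt ring $W=W(k)$, the miniversal ring therefore has the form $W[[t_1,\dots,t_n]]/2I$ for some ideal $I$. If $I$ were proper, setting the $t_i$ equal to zero would lift $X$ to $W/4$. But on a smooth projective surface which lifts to $W/p^2$, one has $H^1(-L)=0$ for every nef and big $L$ \cite[Corollaire 2.8]{DI}. So $I$ is the unit ideal, and $2=0$ in the miniversal ring.
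\end{proof}

We do not decide whether a surface as in Proposition \ref{special} can lift to characteristic zero.

\section{The torsion group of a Godeaux surface}

We now prove Theorem \ref{T4}. Theorems \ref{T1} and \ref{T3} cover the Ekedahl surfaces, so let $X$ have $K^2=\chi=1$ and not be one. By Proposition \ref{ek}, $H^1(-L)=0$ whenever $L\sim K$. We replace $X$ by its canonical model, which changes neither $G=\Pic^\tau X$ nor the cohomology groups below.

For the points of $G$ we follow Reid \cite{R}. If $\alpha\in G(k)$, then $h^0(2K+\alpha)=2$. Applying this to $2\alpha$ gives $h^0(K+\alpha)\le1$. For $\alpha\ne0$, Riemann--Roch shows that $|K+\alpha|$ consists of one curve $C_\alpha$ and that $H^1(K+\alpha)=0$. Any Cartier divisor $C\ge0$ with $C\sim K$ has degree one, so it is an integral curve of arithmetic genus two. Since $H^1(\alpha-C)=0$, the restriction $G\to\Pic^0C$ is injective on points and on tangent spaces.

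No three of the $C_\alpha$ have a common point. Otherwise two of them would cut the same divisor of degree one on the third, contrary to this injectivity. Hence each pencil $|2K+\gamma|$ has at most two members of the form $C_\alpha+C_\beta$. So $G(k)$ is finite, and its order $n$ satisfies $n(n-1)/2\le2n$, that is, $n\le5$. It is not $(\ZZ/2)^2$, for then $|2K|$ would contain three curves $2C_\alpha$. Thus $\Tors X$ is cyclic.

Suppose now that $G$ is not reduced. Then $p_g=q=1$. The identity component of $G$ is $\Spec\Lambda$, where $\Lambda=k[\ep]/(\ep^m)$ and $m\ge2$ is a power of $p$. We must show that $nm\le5$. Let $\cP$ be the Poincar\'e bundle on $X_\Lambda$, and let $C$ be the canonical curve, with equation $x_0$.

Consider the Abel map $P\mapsto\cO_C(P)\otimes\cO_X(-K)$ from the smooth locus of $C$ to $\Pic^0C$. It identifies the invariant one-forms on $\Pic^0C$ with $H^0(\omega_C)$ \cite[Chapter V]{S}. Choose a nonzero invariant form $\omega$ which kills the tangent line of $G$. Its pullback to $G$ is zero. Suppose that the Abel map sends a subscheme of length $l$, supported at a smooth point of $C$, into $G$. Then $\omega$ vanishes at that point to order at least $l-1$, and to order at least $l$ if $p$ divides $l$. We produce such subschemes for the components of $G$.

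Let $\alpha\ne0$. The section of $K+\alpha$ extends to a section of $\cO(K+\alpha)\otimes\cP$. Its zero scheme on $C_\Lambda$ is a relative Cartier divisor of degree one, that is, a $\Lambda$-point of the smooth locus of $C$. The Abel map takes it isomorphically to the component of $G$ at $\alpha$. This gives a zero of $\omega$ of order at least $m$.

For the identity component, suppose $m\ge3$. The cohomology of $\cO(K)\otimes\cP$ is computed, compatibly with base change, by a complex
\[
\Lambda\xrightarrow{\ \mu\ }\Lambda\xrightarrow{\ \mu'\ }\Lambda,\qquad \mu,\mu'\in(\ep).
\]
By duality, $\cP^{-1}$ has a nowhere vanishing section modulo $\mu'$. So $(\mu')=(\ep)$, by the universal property of $\cP$. Hence $\mu\in(\ep^{m-1})$, and $x_0$ extends to a section $x$ of $\cO(K)\otimes\cP$ modulo $\ep^{m-1}$. On $C$ we have $x=\ep y$, where $y$ is a section modulo $\ep^{m-2}$. The reduction of $y$ is nonzero, for otherwise $x/x_0$ would trivialize $\cP$ modulo $\ep^2$. As before, $y$ gives a subscheme of $C$ of length $m-2$ which maps into the identity component. This gives a zero of $\omega$ of order at least $m-3$.

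These zeros lie at distinct points, since they have distinct images in $\Pic^0C$. As $\deg\omega_C=2$, we obtain
\[
(n-1)m+\max(m-3,0)\le2 .
\]
So either $n=1$ and $m\le5$, or $n=m=2$. This proves Theorem \ref{T4}. \qed

\smallskip
Proposition \ref{pic} shows where Reid's argument fails for a member of $\cE_1$ with $p_g=0$. The solutions of $Db=b^2$ form a three-dimensional space over $\mathbb F_2$, and each nonzero solution $b$ is itself an equation for the corresponding curve $C_b$. Three of these seven curves therefore have a common point whenever their equations add up to zero, as the lines of the Fano plane do.

\end{document}
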